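\documentclass{article}
\usepackage[english]{babel}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newcommand{\mcl}[1]{\mathcal{#1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Hamilton cycles in directed and edge-colored expanders with roll-back}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We introduce a way to build spanning cycles with the roll-back method in directed expanders whose degree may be constant.
As an application, we show that every directed $C$-expander is Hamiltonian if $C$ is a sufficiently large constant.
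More generally, a family of $t$ such expanders, with $C$ depending only on $t$, contains a Hamilton cycle whose colors repeat with period $t$.
This extends the theorem of Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov to digraphs and to the colorful setting.

We also show that every $d$-regular digraph with second singular value at most $d-d^{0.995}$ is Hamiltonian once $d$ exceeds an absolute constant.
Even for undirected graphs, earlier results required either a large spectral ratio or a degree growing with the number of vertices.
\end{abstract}

\section{Introduction}\label{sec:introduction}

A basic question about expanders is which subgraphs expansion alone forces them to contain.
In this paper, the subgraph is a Hamilton cycle.
The host is a directed expander, or a family of directed expanders on one vertex set from which the arcs of the cycle must be taken in a prescribed order.
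We make no assumption that the degree grows with the number of vertices.

Our starting point is the roll-back method.
Friedman and Pippenger \cite{FP} showed how to grow trees in an expander one leaf at a time.
Allowing leaves to be removed again makes it possible to join given vertices by paths \cite{Glebov,Mont,DKN}.
Lund and Xu \cite{LX} developed a colorful version of the method and used it to embed edge-colored subdivisions of complete graphs.
Such embeddings can be almost spanning, but the method needs a reserve of unused vertices to the end.

For undirected graphs and a single color, Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov \cite{DMMPS} found Hamilton cycles in all sufficiently good expanders, proving a conjecture of Krivelevich and Sudakov \cite{KS}.
They use roll-back to embed a linking structure, an idea of Hyde, Morrison, M\"uyesser and Pavez-Sign\'e \cite{HMMP}, which can join $k$ entries to $k$ exits according to any permutation.
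In a host of bounded degree, such a structure has $\Omega(k\log k)$ vertices, so the rest of the graph must be covered by $O(n/\log n)$ paths.
This is done with P\'osa rotations.
A rotation reverses part of a path, and so it respects neither directions nor color patterns.

Our main technical contribution is a substitute for the linking structure, which we call a \emph{merger}.
A merger only has to close up $k$ given paths into a single cycle, and we construct one with $k$ linear in $n$.
It then suffices to cover the rest of the host by $\gamma n$ paths for a small constant $\gamma$, and no rotations are needed.
The construction rests on the following observation.
Roll-back finds a subdivision of a large cubic bipartite graph cheaply, provided that we do not specify which cubic graph it is.
Whichever graph we get has exponentially many perfect matchings.
By the Sauer--Shelah lemma, it therefore has many edges that can be switched in and out of a perfect matching independently.
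Each such edge can absorb one cycle.
Switching permutes the other paths in a way that we do not control, but a smaller merger repairs this.

\subsection{Notation and definitions for digraphs}

Digraphs have no loops or repeated arcs, but may contain both $uv$ and $vu$.
We identify an undirected graph with the digraph that has two opposite arcs for each edge.
Hosts have $n\geq3$ vertices, and logarithms are to base $2$.
For $S\subseteq V(G)$, let $\Gamma^+_G(S)$ and $\Gamma^-_G(S)$ be the sets of out-neighbors and in-neighbors of vertices of $S$, and let $N_G^\pm(S)=\Gamma_G^\pm(S)\setminus S$.
A statement involving $\pm$ is asserted for both signs.
We write $e(S,S')$ for the number of arcs from $S$ to $S'$.

A digraph is \emph{$s$-joined} if $e(S,S')>0$ for all disjoint $S,S'$ with $|S|,|S'|\geq s$.
As in \cite{DMMPS}, a digraph on $n$ vertices is a \emph{$C$-expander} if it is $\frac n{2C}$-joined and
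\[
 |N^\pm(S)|\geq C|S|\qquad\text{whenever }|S|<\frac n{2C}.
\]
It is \emph{$(p,\beta)$-jumbled} if $|e(S,S')-p|S||S'||\leq\beta\sqrt{|S||S'|}$ for all $S,S'$.
It is an \emph{$(n,d,\lambda)$-digraph} if all in-degrees and out-degrees equal $d$ and the second largest singular value of its adjacency matrix is at most $\lambda$.
For undirected graphs, this is the usual notion of an $(n,d,\lambda)$-graph.

\begin{proposition}\label{prop:jumbled}
Let $C\geq2$, $0<\gamma\leq1$ and $\eta=\gamma/(3C+3)$.
If $G$ is $(p,\beta)$-jumbled with $\beta\leq\eta pn$, and all in-degrees and out-degrees are at least $\gamma pn$, then $G$ is a $C$-expander.
\end{proposition}

\begin{proof}
Any two sets of more than $\eta n$ vertices have an arc from the first to the second.
Hence $G$ is $\frac n{2C}$-joined, and $|N^\pm(S)|\geq n/2$ whenever $\eta n<|S|<n/2C$.
Suppose that $|S|\leq\eta n$ and $|N^+(S)|<C|S|$, and put $S'=S\cup N^+(S)$.
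Then
\[
 \gamma pn|S|\leq e(S,S')\leq 2(C+1)\eta pn|S|,
\]
a contradiction. The argument for in-neighbors is the same.
\end{proof}

\subsection{Hamilton cycles in expanders and in families of expanders}

The benchmark for our results is the following theorem.

\begin{theorem}[\cite{DMMPS}]\label{thm:dmmps}
There is a constant $C$ such that every undirected $C$-expander is Hamiltonian.
\end{theorem}

We prove that the same holds for digraphs.

\begin{theorem}\label{thm:directed}
There is a constant $C$ such that every directed $C$-expander has a directed Hamilton cycle.
\end{theorem}

The proof does not use Theorem \ref{thm:dmmps}, and so gives a new proof of it.
As far as we know, all earlier results on Hamilton cycles in sparse pseudorandom digraphs, such as those in \cite{FNNPS}, require the degree to grow with $n$.
Theorem \ref{thm:directed} is the case $t=1$ of the following colorful statement.

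\begin{theorem}\label{thm:colored}
For every $t\geq1$ there is a constant $C$ with the following property.
Let $\mcl G=\{G_1,\ldots,G_t\}$ be a family of directed $C$-expanders on the same $n$ vertices, where $t$ divides $n$.
Then the vertices have a cyclic ordering $v_1,\ldots,v_n$ such that $v_jv_{j+1}\in E(G_i)$ whenever $j\equiv i\pmod t$.
\end{theorem}

The $G_i$ need not be distinct, so Theorem \ref{thm:colored} gives every color pattern of period $t$.
Taking each $G_i$ to be a fixed digraph or its reverse gives every orientation of the Hamilton cycle of period $t$.
Compared with the results of \cite{LX}, the embedding is spanning, but the coloring must be periodic.
Our method does not handle arbitrary colorings.
For families of random graphs of logarithmic degree, those were treated by Christoph, Martinsson and Milojevi\'c \cite{CMM}.

Theorem \ref{thm:dmmps} applies to $(n,d,\lambda)$-graphs when $d/\lambda$ is a large constant.
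Brada\v c and Janzer \cite{BJ} proved Hamiltonicity of regular graphs under much weaker expansion, provided that $d$ is at least polylogarithmic in $n$; see also M\"uyesser \cite{Muy}.
Our second application needs neither a large ratio nor a degree that grows with $n$.

\begin{theorem}\label{thm:gap}
There is a constant $d_0$ such that every $(n,d,\lambda)$-digraph with $d\geq d_0$ and
\[
 \lambda\leq d-d^{0.995}
\]
has a directed Hamilton cycle.
\end{theorem}

In particular, the constant ratio in the Krivelevich--Sudakov conjecture can be taken to be $1+\varepsilon$ for any $\varepsilon>0$, in graphs and in digraphs, as soon as $d\geq(2/\varepsilon)^{O(1)}$.
Some polynomial relation between $d$ and $\varepsilon$ is necessary.
For $4\mid d$, delete $d/4$ disjoint edges from each of two copies of $K_{d+1}$, and join a new vertex to the $d$ vertices that lost an edge.
The resulting $d$-regular graph has a cut vertex.
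It has $d-\lambda\geq d^{-O(1)}$, as does every connected non-bipartite regular graph on $O(d)$ vertices.

Because Theorem \ref{thm:gap} holds for digraphs, it also covers bipartite graphs.

\begin{corollary}
Let $G$ be a $d$-regular bipartite graph with $d>d_0$ and second largest eigenvalue at most $d-2d^{0.995}$.
Then every perfect matching of $G$ lies in a Hamilton cycle.
\end{corollary}

\begin{proof}
Order the vertices so that the matching is the diagonal of the biadjacency matrix $B$.
Then $B-I$ is the adjacency matrix of a $(d-1)$-regular digraph with second singular value at most $d-2d^{0.995}+1$.
Theorem \ref{thm:gap} gives a Hamilton cycle in this digraph, which is a Hamilton cycle of $G$ through the matching.
\end{proof}

\subsection{Spanning distance cycles in subsets of finite vector spaces}

The colorful roll-back method was developed partly in order to find distance configurations in finite vector spaces \cite{CL,LX}.
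Let $q$ be an odd prime power, let $m\geq2$, and write $\|x\|=x_1^2+\cdots+x_m^2$ for $x\in\mathbb F_q^m$.
For $r\neq0$, the graph joining $x$ to $y$ when $\|x-y\|=r$ is $(q^{-1},2q^{(m-1)/2})$-jumbled \cite[Theorem 2.1]{BCCHIP}, and so are its induced subgraphs.
Proposition \ref{prop:jumbled} and Theorem \ref{thm:colored} therefore give a configuration that uses every point of the set.

\begin{corollary}[Spanning distance cycles]
For all $t\geq1$ and $0<\gamma\leq1$ there is a constant $C$ with the following property.
Let $r_1,\ldots,r_t\in\mathbb F_q^*$, and let $E\subseteq\mathbb F_q^m$ satisfy $|E|\geq Cq^{(m+1)/2}$ and $t\mid|E|$.
Suppose that, for each $i$, every point of $E$ is at distance $r_i$ from at least $\gamma|E|/q$ points of $E$.
Then $E$ has a cyclic ordering in which the consecutive distances are $r_1,\ldots,r_t,r_1,\ldots,r_t,\ldots$
\end{corollary}

Mergers are constructed in Section \ref{sec:mergers}.
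We use them to prove Theorems \ref{thm:directed} and \ref{thm:colored} in Section \ref{sec:families}, and Theorem \ref{thm:gap} in Section \ref{sec:gap}.

\section{Building mergers with roll-back}\label{sec:mergers}

We use roll-back in a bipartite form, which goes back to Feldman, Friedman and Pippenger \cite{FFP}.
As in \cite{CL,LX}, one side will consist of pairs formed by a vertex and a color or direction.

Fix positive integers $s,c$ and a bipartite graph with parts $L$ and $R$.
The elements of $L$ are called \emph{requests}.
An \emph{assignment} is a set $M$ of edges with $d_M(x)\leq c$ for $x\in L$ and $d_M(y)\leq1$ for $y\in R$.
Let $R(M)$ be the set of vertices of $R$ that it covers, and for $S\subseteq L$ put
\[
 f_M(S)=|\Gamma(S)\setminus R(M)|-\sum_{x\in S}\bigl(c-d_M(x)\bigr).
\]
We call $M$ \emph{good} if $f_M(S)\geq0$ whenever $|S|\leq2s$.

\begin{lemma}[Roll-back Lemma]\label{lem:rollback}
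Let $K>c$, and suppose that $|\Gamma(S)|\geq K|S|$ for every $S\subseteq L$ with $|S|\leq2s$.
\begin{enumerate}[label=(\roman*)]
\item The empty assignment is good, and every subset of a good assignment is good.
\item If $M$ is good, $|M|\leq(K-c)s$ and $d_M(x)<c$, then $M+xy$ is a good assignment for some $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
For an assignment $M+xy$ we have
\[
 f_{M+xy}(S)=f_M(S)+\mathbf 1[x\in S]-\mathbf 1[y\in\Gamma(S)].
\]
Since $x\in S$ implies $y\in\Gamma(S)$, deleting an edge never decreases $f$. This gives (i).

For (ii), call $S$ \emph{tight} if $|S|\leq2s$ and $f_M(S)=0$.
As $f_M(S)\geq(K-c)|S|-|M|$, a tight set has at most $s$ elements.
The function $f_M$ is submodular, so the union of two tight sets is tight.
Hence the union $S^*$ of all tight sets avoiding $x$ is tight.
From $f_M(S^*\cup\{x\})\geq0$ we see that $x$ has a neighbor $y\notin R(M)\cup\Gamma(S^*)$.
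Adding $xy$ decreases $f$ by at most one, and does not decrease it on any tight set.
\end{proof}

The next definition records what we need in order to route paths.

\begin{definition}
An \emph{$s$-router} is a digraph $J$ whose vertex set is partitioned into a set $T$ of \emph{terminals} and a \emph{reservoir} $R$, such that $J[R]$ is $s$-joined and $|\Gamma_J^\pm(S)\cap R|\geq30|S|$ for every $S\subseteq V(J)$ with $|S|\leq2s$.
\end{definition}

A \emph{zigzag} from $u$ to $v$ is a path of odd length of the form $u\to\cdot\leftarrow\cdot\to\cdots\leftarrow\cdot\to v$.
For disjoint sets $A,B$ of size $w$, an \emph{$A$--$B$ linkage} is a set of $w$ disjoint paths from $A$ to $B$.
We never prescribe which vertex of $A$ is joined to which vertex of $B$.
The \emph{cost} of a linkage of size $w\leq s$ is
\[
 \kappa(w)=11w\log(2s/w).
\]
Thus large linkages have a small cost per path.

\begin{lemma}[Linkage Lemma]\label{lem:linkage}
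Let $J$ be an $s$-router.
For $i\in I$, let $A_i,B_i$ be disjoint sets of $w_i$ terminals, where $1\leq w_i\leq s$.
Suppose that each terminal lies in $A_i\cup B_i$ for at most three indices $i$, and that $\sum_i\kappa(w_i)\leq s$.
For each $i$, choose one of three shapes: directed paths, zigzags of length $1$ modulo $4$, or zigzags of length $3$ modulo $4$.
Then $J$ contains, for each $i$, an $A_i$--$B_i$ linkage of the chosen shape with at most $\kappa(w_i)$ arcs in total.
All the paths have length at least $3$, and their interiors are pairwise disjoint subsets of $R$.
\end{lemma}

\begin{proof}
Take the requests to be the pairs $(v,\pm)$ with $v\in V(J)$, where $(v,\pm)$ is adjacent to $\Gamma^\pm_J(v)\cap R$.
At least half of any set of requests have the same sign, so Lemma \ref{lem:rollback} applies with $K=15$ and $c=3$.
We find the paths one at a time.
We maintain a good assignment $M$ in which $R(M)$ is the set of interior vertices used so far.

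Suppose that $r$ vertices in each of $A_i$ and $B_i$ are still unlinked, and let $h=\lceil\log(s/r)\rceil$.
Choose a length $\rho\in[2h+3,2h+6]$ permitted by the shape.
This determines the direction of each arc of the next path.
From each unlinked vertex of $A_i$, grow a path of length $\rho-2h-2$ followed by a complete binary tree of height $h$.
From each unlinked vertex of $B_i$, grow one arc followed by a complete binary tree of height $h$.
Orient the arcs level by level as the two ends of the next path require.
Each new vertex is obtained by extending $M$ at the appropriate request of its parent, and no request is used more than three times.
Since $r2^h<2s$, the trees have at most $4r2^h+r\leq9s$ new vertices.
So $|M|\leq10s$ throughout, and every extension is possible.

Each side has $r2^h\geq s$ leaves.
Hence there is an arc of the required direction between a leaf on one side and a leaf on the other.
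This completes a path of length $\rho$.
Delete from $M$ the edges covering the new vertices that are not on this path.

The total length of the $i$th linkage is at most
\[
 \sum_{r=1}^{w_i}\bigl(2\log(s/r)+8\bigr)\leq2w_i\log(es/w_i)+8w_i\leq\kappa(w_i).\qedhere
\]
\end{proof}

We now define the structure that we want to build.

\begin{definition}
Let $U$ be a digraph, and let $X,Y\subseteq V(U)$ be disjoint sets of size $k$.
We say that $U$ is a \emph{$k$-merger} with \emph{entries} $X$ and \emph{exits} $Y$ if the following holds for every bijection $\pi:Y\to X$.
After a new arc $y\pi(y)$ is added for each $y\in Y$, there is a Hamilton cycle through all the new arcs.
\end{definition}

We also write $\pi$ for the set of new arcs.
A directed path of positive length is a $1$-merger, and prolonging the entries and exits of a merger by disjoint directed paths gives a merger.
Replacing the new arcs by paths gives the following property.
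\begin{itemize}
\item[$(*)$] If $U\subseteq G$ is a merger, and $G$ has a directed $Y$--$X$ linkage whose interiors partition $V(G)\setminus V(U)$, then this linkage extends to a Hamilton cycle of $G$.
\end{itemize}

There are two ways to enlarge a merger.
The first increases $k$ by one.
It is a variant of the absorbers used in \cite{FNNPS,Mont}.

\begin{lemma}[Single Extension Lemma]\label{lem:single}
Let $U$ be a $k$-merger with entries $X$ and exits $Y$, and let $y\in Y$.
Let $w$ be odd, and let $H$ be a cycle, disjoint from $U$, with arcs $a_ib_i$ and $a_ib_{i+1}$ for $i\in\mathbb Z_{w+1}$.
Add directed paths from $y$ to $a_1$ and from $b_i$ to $a_{i+1}$ for $1\leq i<w$, with new and disjoint interiors.
The result is a $(k+1)$-merger with entries $X\cup\{a_0\}$ and exits $(Y\setminus\{y\})\cup\{b_0,b_w\}$.
\end{lemma}

\begin{proof}
Let $\pi$ be a bijection from the new exits to the new entries.
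Let $\Sigma$ consist of $\pi$, the added paths, and a perfect matching of $H$ to be specified.
Then $\Sigma$ is a disjoint union of a $Y$--$X$ linkage and some cycles, and it covers every vertex outside $U$.
By $(*)$, it suffices to choose the matching so that $\Sigma$ has no cycle.

If $\pi(b_0)\neq a_0$, take the arcs $a_ib_i$.
The path of $\Sigma$ starting at $y$ visits $a_1,b_1,\ldots,a_w,b_w$, and $a_0,b_0$ do not form a cycle.
If $\pi(b_0)=a_0$, take the arcs $a_ib_{i+1}$.
Since $w$ is odd, the path starting at $y$ visits
\[
 a_1,b_2,a_3,\ldots,a_w,\ b_0,a_0,\ b_1,a_2,b_3,\ldots,b_w,
\]
which are all the vertices of $H$.
\end{proof}

Lemma \ref{lem:single} uses about $\log^2n$ vertices in a sparse host, so by itself it cannot give a merger with linearly many entries.
The second extension is much cheaper.

\begin{definition}
A \emph{block} is a digraph $H$ whose vertices are partitioned into \emph{tails} and \emph{heads}, with all arcs going from tails to heads, together with an induced matching $F$ of \emph{switches}.
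We require that, for every $F'\subseteq F$, there is a perfect matching $M$ of $H$ with $M\cap F=F'$.
\end{definition}

Any subset of $F$ can also serve as the set of switches.

\begin{lemma}[Block Extension Lemma]\label{lem:blockext}
Let $U$ be a $k$-merger with entries $X$ and exits $Y$, and let $H$ be a block disjoint from $U$ with switches $F$.
Let $A_F,B_F$ be the tails and heads covered by $F$, and let $A_0,B_0$ be the remaining tails and heads.
Let $Y_0\subseteq Y$, and let $\mcl L$ be a directed $Y_0$--$A_0$ linkage whose interior avoids $U\cup H$.
Then $U\cup H\cup\mcl L$ is a $(k+|F|)$-merger with entries $X\cup A_F$ and exits $(Y\setminus Y_0)\cup B_0\cup B_F$.
\end{lemma}

\begin{proof}
Let $\pi$ be a bijection from the new exits to the new entries.
The arcs of $F\cup\pi$ form disjoint paths and cycles.
Let $F^*\subseteq F$ contain exactly one switch from each of these cycles, and choose a perfect matching $M$ of $H$ with $M\cap F=F\setminus F^*$.
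Then $\Sigma=M\cup\mcl L\cup\pi$ is a disjoint union of a $Y$--$X$ linkage and some cycles, and it covers every vertex outside $U$.
By $(*)$, it suffices to show that $\Sigma$ has no cycle.

Suppose that $Q$ is a cycle of $\Sigma$.
It avoids $\mcl L$, and in particular $A_0$, since following $\mcl L$ backwards leads to $Y$.
By the choice of $F^*$, the cycle $Q$ is not contained in $(F\setminus F^*)\cup\pi$.
So it uses an arc of $M\setminus F$.
The tail $a$ of this arc lies in $A_F$, and hence is the tail of a switch $ab\in F^*$.
The rest of the cycle of $F\cup\pi$ through $ab$ is a path from $b$ to $a$ in $\Sigma$, so $b$ lies on $Q$.
The arc of $M$ entering $b$ is not a switch.
As $F$ is induced, its tail lies in $A_0$, a contradiction.
\end{proof}

To find blocks, we use two classical results.
Voorhoeve \cite{Voorhoeve} proved that every cubic bipartite multigraph on $2m$ vertices has at least $(4/3)^m$ perfect matchings.
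The Sauer--Shelah lemma \cite{Sauer,Shelah} states that a family of more than $\sum_{i\leq j}\binom Ni$ subsets of an $N$-element set \emph{shatters} some set $F$ of size $j+1$.
This means that every subset of $F$ is the intersection of $F$ with a member of the family.

\begin{lemma}[Block Lemma]\label{lem:block}
Let $H$ be the union of three $A$--$B$ linkages of size $m$, whose paths are internally disjoint zigzags of length at least $3$.
Then $H$ is a block with $\lceil m/60\rceil$ switches, all of whose tails lie in $A$.
\end{lemma}

\begin{proof}
Replacing each zigzag by an edge gives a cubic bipartite multigraph $H_0$ with $3m$ edges.
A perfect matching $M_0$ of $H_0$ gives a perfect matching of $H$.
Take the odd-numbered arcs of the zigzags in $M_0$ and the even-numbered arcs of all the other zigzags.
This matching contains the first arc of a zigzag exactly when that zigzag is in $M_0$.

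Since
\[
 \sum_{i\leq m/20}\binom{3m}{i}\leq(60e)^{m/20}<(4/3)^m,
\]
the perfect matchings of $H_0$ shatter a set of more than $m/20$ edges.
At least $\lceil m/60\rceil$ of these belong to the same linkage.
The first arcs of the corresponding zigzags form an induced matching of $H$, and we take them as the switches.
\end{proof}

In Section \ref{sec:gap} the routers will appear in the host only as subdivisions.
A \emph{directed subdivision} of $J$ replaces each arc $uv$ by a directed path from $u$ to $v$.
An \emph{$\ell$-zigzag subdivision} replaces it by a zigzag of length $\ell$ from $u$ to $v$.
In both cases the interiors are new and disjoint.
The first kind takes directed paths to directed paths.
The second takes zigzags to zigzags, and multiplies their lengths by $\ell$.

\begin{theorem}[Merger Theorem]\label{thm:merger}
There is a constant $c_0>0$ with the following property.
Let $k,\ell,s$ be positive integers with $k\leq s$ and
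\[
 k\ell\log^2(2\ell s/k)\leq c_0s.
\]
Let $\widehat J_1$ be an $\ell$-zigzag subdivision of an $s$-router $J_1$ with at least $s$ terminals.
Let $X,Y$ be disjoint sets of $k$ vertices outside $\widehat J_1$.
Let $\widehat J_2$ be a directed subdivision of an $s$-router $J_2$ whose terminals include $V(\widehat J_1)\cup X\cup Y$.
Then $\widehat J_1\cup\widehat J_2$ contains a $k$-merger with entries $X$ and exits $Y$.
\end{theorem}

\begin{proof}
We describe the construction as a list of zigzag linkages in $J_1$ and a list of directed linkages in $J_2$.
The first list will depend only on $k,\ell,s$, and the second only on the paths found for the first.
No terminal will be used more than three times in either list.
So the Linkage Lemma supplies all the paths once we check that each list has cost at most $s$.

Put $\Lambda(x)=\log(2\ell s/x)$, so that $\Lambda(x)\geq1$ for $x\leq k$.
Begin with a path through $J_2$ between two terminals of $J_1$, which is a $1$-merger.
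Suppose that we have an $x$-merger with $x<k$.
Write $\Lambda=\Lambda(x)$ and
\[
 m=\left\lfloor\frac{x}{256\ell\Lambda}\right\rfloor.
\]

Suppose first that $m=0$.
Then $\log(2s)=\Lambda+\log(x/\ell)\leq10\Lambda$.
Join two new terminals of $J_1$ by two zigzags, of lengths $1$ and $3$ modulo $4$.
In $\widehat J_1$ they form a cycle with alternating directions, whose length is $O(\ell\Lambda)$ and is divisible by $4$.
Apply Lemma \ref{lem:single} to this cycle, using $O(\ell\Lambda)$ linkages of size one in $J_2$.
We obtain an $(x+1)$-merger at a cost of $O(\ell\Lambda^2)$.

Now suppose that $m\geq1$.
Then $\log(2s/m)\leq\Lambda+\log(512\Lambda)\leq11\Lambda$.
Join two sets of $m$ new terminals of $J_1$ by three zigzag linkages.
By Lemma \ref{lem:block}, their union in $\widehat J_1$ is a block with $\lceil m/60\rceil$ switches.
We keep $\min\{\lceil m/60\rceil,k-x\}$ of the switches.
The block has at most $3\ell\kappa(m)$ vertices, so the number $w$ of tails not covered by switches satisfies
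\[
 m\leq w\leq17\ell m\log(2s/m)\leq187\ell m\Lambda\leq x.
\]
We can therefore link $w$ exits of the merger to these tails through $J_2$, and apply Lemma \ref{lem:blockext}.
This step costs $3\kappa(m)+\kappa(w)=O(\ell m\Lambda^2)$.

In both cases the step costs $O(\ell g\Lambda(x)^2)$, where $g=\max\{1,\lceil m/60\rceil\}\leq x$.
Every step except possibly the last increases $x$ by exactly $g$.
Hence the values of $g$ over the steps with $2^{-j-1}k<x\leq2^{-j}k$ sum to at most $2^{1-j}k$.
For these steps, $\Lambda(x)\leq\Lambda(k)+j+1$.
The total cost of the steps is thus
\[
 O\Bigl(\ell k\sum_{j\geq0}2^{-j}\bigl(\Lambda(k)+j+1\bigr)^2\Bigr)=O\bigl(\ell k\Lambda(k)^2\bigr).
\]
When $x=k$, we finish by linking $X$ to the entries and the exits to $Y$ through $J_2$.
The same bound covers these two linkages, the initial path, and the number of terminals of $J_1$ that we used.
It is at most $s$ if $c_0$ is small enough.
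\end{proof}

\section{Hamilton cycles in families of expanders}\label{sec:families}

To apply $(*)$, we must attach the paths covering the rest of the host to the merger, and every entry and exit must be used.
The following consequence of K\"onig's theorem does this.

\begin{lemma}\label{lem:closing}
Consider a bipartite graph with parts $A\cup A^*$ and $B\cup B^*$, where the unions are disjoint, $|A|=|B|$ and $|A^*|=|B^*|\leq2s$.
Suppose that:
\begin{enumerate}[label=(\roman*)]
\item there is an edge between any $s$ vertices of $A$ and any $s$ vertices of $B$;
\item every set $S$ of at most $s$ vertices contained in $A$ or in $A^*$ has at least $3|S|$ neighbors in $B$, and every such set contained in $B$ or in $B^*$ has at least $3|S|$ neighbors in $A$.
\end{enumerate}
Then there is a perfect matching with no edge between $A^*$ and $B^*$.
\end{lemma}

\begin{proof}
Delete the edges between $A^*$ and $B^*$, and suppose that there is no perfect matching.
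Then there are sets $S\subseteq A\cup A^*$ and $S'\subseteq B\cup B^*$ with no edge between them and with $|S|+|S'|>|A|+|A^*|$.
Each of $S,S'$ has fewer neighbors than elements.
By (i) and symmetry, we may assume that $|S\cap A|<s$, so that $|S|<3s$.
Then $S$ has a subset of size between $|S|/3$ and $s$ that lies in $A$ or in $A^*$.
By (ii), $S$ has at least $|S|$ neighbors, a contradiction.
\end{proof}

A $C$-expander with $n\leq2C$ is complete, so we assume that $n>2C$.
Throughout this section, $s=\lceil n/2C\rceil\leq n/C$.
If $C\geq9$, then
\begin{equation}\label{eq:smallsets}
 |\Gamma^\pm(S)|\geq C|S|/3\qquad\text{whenever }|S|\leq2s.
\end{equation}
For $|S|<s$ this follows from the definition, and for $|S|\geq s$ joinedness gives $|N^\pm(S)|\geq n-3s$.

We need small sets to expand into several prescribed parts of the vertex set.
This can fail on a small exceptional set, which we identify by a maximality argument as in \cite{Mont,LX}.
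We then hide the exceptional set in the interiors of paths.
Call a directed path \emph{periodic} if its length is a multiple of $t$, possibly zero, and its $j$th arc lies in $G_i$ whenever $j\equiv i\pmod t$.

\begin{lemma}\label{lem:tidy}
For all integers $t,m\geq1$ and $K\geq2$ there is $L$ such that the following holds.
Let $G_1,\ldots,G_t$ be $C$-expanders on a vertex set $V$, where $C\geq L$.
Let $Z_0,\ldots,Z_m\subseteq V$ be disjoint sets of size at least $Ls$.
Then there are a set $V^*$ with $|V^*|\leq Ls$ and a partition $\mcl Q$ of $V$ into periodic paths with the following properties.
Each vertex outside $V^*$ is a one-vertex path of $\mcl Q$, and every set $S$ of at most $2s$ endpoints of paths of $\mcl Q$ satisfies
\[
 |\Gamma^\pm_{G_i}(S)\cap(Z_j\setminus V^*)|\geq K|S|\qquad(i\in[t],\ j\in[m]).
\]
\end{lemma}

\begin{proof}
Put $a=2t(m+2)$, $K_1=a(K+6ta)$ and $L=3K_1+a+5$.
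A \emph{type} is a pair $\tau=(i,\pm)$, and we write $\Gamma_\tau$ for $\Gamma_{G_i}^\pm$.
Consider systems of pairwise disjoint sets $S_{\tau,j}$, one for each type $\tau$ and each $0\leq j\leq m$, such that
\[
 |S_{\tau,j}|\leq s\qquad\text{and}\qquad|\Gamma_\tau(S_{\tau,j})\cap(Z_j\setminus S_0)|\leq K_1|S_{\tau,j}|,
\]
where $S_0$ is the union of the system.
Choose one with $|S_0|$ maximum. Note that $|S_0|\leq as$.

We claim that, for all $\tau$ and $j$,
\begin{equation}\label{eq:clean}
 |\Gamma_\tau(S)\cap(Z_j\setminus S_0)|\geq K_1|S|\qquad\text{whenever }S\subseteq V\setminus S_0\text{ and }|S|\leq2s.
\end{equation}
If $S$ violates this, then $S'=S_{\tau,j}\cup S$ satisfies $|\Gamma_\tau(S')\cap(Z_j\setminus S_0)|\leq K_1|S'|$.
By maximality, $s<|S'|\leq3s$.
Joinedness leaves fewer than $s$ vertices outside $S'\cup\Gamma_\tau(S')$.
Hence $|Z_j|<(4+a+3K_1)s$, a contradiction.

Now introduce a request $(v,\tau)$, adjacent to $\Gamma_\tau(v)$, for each $v\in S_0$.
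Introduce a request $(v,\tau,j)$, adjacent to $\Gamma_\tau(v)\cap(Z_j\setminus S_0)$, for each $v\notin S_0$ and $0\leq j\leq m$.
There are $a$ kinds of request if we ignore $v$.
By \eqref{eq:smallsets} and \eqref{eq:clean}, every set of at most $2s$ requests expands by a factor of at least $K_1/a=K+6ta$.
So Lemma \ref{lem:rollback}, with $c=K$, lets us extend a good assignment $M$ as long as $|M|\leq6tas$.

First assign two vertices to each request $(v,\tau)$ with $v\in S_0$, and call them \emph{children} of $v$ of type $\tau$.
Each vertex has at most one parent, so the cycles of the parent relation are disjoint.
Discard one parent--child pair from each cycle, leaving $M$ unchanged.
The relation is now a forest in which every $v\in S_0$ still has a child of each type.

Go through $S_0$ in an order in which parents precede their children.
If $v$ does not yet lie on a path, grow a path from $v$ in both directions.
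Use the types $(1,+),(2,+),\ldots$ cyclically going forwards, and the types $(t,-),(t-1,-),\ldots$ cyclically going backwards.
If the current end $u$ lies in $S_0$, move to a child of $u$ of the required type $\tau$.
If $u\notin S_0$, stop when the number of steps in this direction is divisible by $t$.
Otherwise extend $M$ at the request $(u,\tau,0)$ and move to the new vertex, which again lies outside $S_0$.
This produces a periodic path with both ends outside $S_0$.
It avoids the earlier paths, since an earlier path containing a descendant of $v$ would contain $v$.

In total, $|M|\leq4t|S_0|+2(t-1)|S_0|\leq6tas$.
Put $V^*=S_0\cup R(M)$, and let $\mcl Q$ consist of the paths constructed and all remaining vertices.
No request $(v,\tau,j)$ with $j\geq1$ has been used, so the required expansion follows from the goodness of $M$.
\end{proof}

We can now prove the first two main results.

\begin{proof}[Proof of Theorem \ref{thm:directed}]
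Let $\gamma>0$ be a small absolute constant, and let $C$ be large in terms of $\gamma$.
Put $k=\lfloor\gamma n\rfloor$ and $s_1=\lfloor n/1000\rfloor$.
Apply Lemma \ref{lem:tidy} with $t=1$, $m=5$ and $K=30$, to sets $Z_0,\ldots,Z_3$ of size $\lfloor n/5\rfloor$ and sets $Z_4,Z_5$ of size $k$.
Write $Z_j'=Z_j\setminus V^*$.

Let $G'$ be the digraph on $\mcl Q$ with an arc $QQ'$ whenever the host has an arc from the last vertex of $Q$ to the first vertex of $Q'\neq Q$.
It suffices to find a Hamilton cycle in $G'$.
This digraph is $s$-joined, and
\begin{equation}\label{eq:contracted}
 |\Gamma_{G'}^\pm(S)\cap Z'_j|\geq30|S|\qquad(j\in[5],\ |S|\leq2s).
\end{equation}
For $j\leq3$, the same bound holds when $2s<|S|\leq2s_1$, because joinedness makes the left side at least $|Z_j'|-2s_1-s\geq60s_1$.

Using vertices of $Z_0'$, enlarge $Z_4'$ and $Z_5'$ to disjoint sets $A$ and $B$ of size $k$.
Then $G'$ induces an $s_1$-router $J_1$ with terminals $Z_1'$ and reservoir $Z_2'$.
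It also induces an $s_1$-router $J_2$ with terminals $Z_1'\cup Z_2'\cup A\cup B$ and reservoir $Z_3'$.
As $\gamma$ is small, Theorem \ref{thm:merger} with $\ell=1$ gives a merger $U\subseteq G'$ with entries $B$ and exits $A$.

Partition $G'-V(U)$ into as few directed paths as possible.
There are fewer than $2s$ of them, since otherwise joinedness would let us concatenate two.
Let $A^*$ and $B^*$ be disjoint copies of the sets of their last and first vertices.
Consider the bipartite graph of arcs from $A\cup A^*$ to $B\cup B^*$.
It satisfies the hypotheses of Lemma \ref{lem:closing}, by joinedness and \eqref{eq:contracted}.
The resulting matching, together with the paths, is a directed $A$--$B$ linkage whose interiors partition $V(G')\setminus V(U)$.
The theorem follows from $(*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:colored}]
Let $C_1\geq2$ be an integer for which Theorem \ref{thm:directed} holds, and let $C$ be large in terms of $C_1$ and $t$.
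Apply Lemma \ref{lem:tidy} with $m=t$ and $K=C_1+1$, to disjoint sets $Z_0,\ldots,Z_t$ of size $\lfloor n/2t\rfloor$.
The number of vertices of a periodic path is $1$ modulo $t$, so $n'=|\mcl Q|/t$ is an integer.
Also $n'\geq(n-Ls)/t$.
We can therefore partition $\mcl Q$ into sets $V_1,\ldots,V_t$ of size $n'$ such that $Z_i\setminus V^*\subseteq V_i$ and all paths of positive length lie in $V_1$.

For $1\leq i<t$, apply Lemma \ref{lem:closing} with $A^*=B^*=\emptyset$.
It gives a perfect matching in $G_i$ from the last vertices of the paths in $V_i$ to the vertices of $V_{i+1}$.
We obtain a partition of the vertex set into $n'$ paths.
Each follows the required color pattern, starting with color $1$ and stopping just before an arc of color $t$.

Let $G'$ be the digraph on these paths with an arc $QQ'$ whenever $G_t$ has an arc from the last vertex of $Q$ to the first vertex of $Q'\neq Q$.
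It is $s$-joined, and $s\leq n'/2C_1$.
The vertices of $Z_1\setminus V^*$ are first vertices of paths, and those of $Z_t\setminus V^*$ are last vertices.
Hence $|N_{G'}^\pm(S)|\geq(K-1)|S|=C_1|S|$ whenever $|S|\leq2s$.
If $2s<|S|<n'/2C_1$, then $|N_{G'}^\pm(S)|\geq n'-|S|-s\geq n'/2$.
So $G'$ is a $C_1$-expander, and a Hamilton cycle of $G'$ gives the required ordering.
\end{proof}

\section{Hamilton cycles from a small spectral gap}\label{sec:gap}

Throughout this section, $G$ is an $(n,d,\lambda)$-digraph with $d$ sufficiently large and $\lambda\leq(1-\varepsilon)d$, where $\varepsilon=d^{-1/200}$.
Let $\ell$ be the largest odd integer with $\ell\leq d^{1/100}$.
Then $(1-\varepsilon)^\ell\leq1/d$.

Small sets in $G$ may expand only by a factor close to $1$, so we cannot use roll-back in $G$ directly.
Instead, we build routers whose arcs are random walks of length $\ell$.
These walks must occupy only a small part of each neighborhood, so that the rest of $G$ can still be covered.

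A set is \emph{$\alpha$-sparse} if every vertex of $G$ has at most $\alpha d$ out-neighbors and at most $\alpha d$ in-neighbors in it.
Such a set has at most $\alpha n$ vertices.
A set is \emph{$\theta$-uniform} if all these numbers of neighbors lie between $\theta d/3$ and $3\theta d$.
We use the Chernoff--Hoeffding bounds and the Lov\'asz local lemma in their standard forms \cite{AS}.

\begin{lemma}\label{lem:uniform}
If $W$ is $\frac1{10}$-sparse and $\ell^{-30}\leq\theta\leq1$, then there is a set disjoint from $W$ in which every vertex has between $\frac34\theta d$ and $\frac54\theta d$ out-neighbors, and likewise for in-neighbors.
\end{lemma}

\begin{proof}
Select each vertex outside $W$ independently with probability $\theta$.
The condition at a given vertex fails with probability $e^{-\Omega(\theta d)}$, where $\theta d\geq d^{0.7}$.
It is independent of all but $O(d^2)$ of the other conditions, so the local lemma applies.
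\end{proof}

The next lemma provides the walks.
Its proof applies the local lemma to connected sets, as in the work of Bilu and Linial \cite{BL}.

\begin{lemma}\label{lem:walks}
Let $\ell^{-30}\leq\theta\leq\alpha\leq\ell^{-6}$ and $s=\lfloor\theta n/2000\rfloor$, and let $W$ be $\alpha$-sparse.
For $j=1,2$, let $T_j,R_j\subseteq W$ with $R_j$ being $\theta$-uniform, and let $\omega_j$ be an orientation of a path of length $\ell$.
Then there are families $\mcl P_1,\mcl P_2$ of paths, where those in $\mcl P_j$ lead from $T_j$ to $R_j$ and have orientation $\omega_j$, with the following properties.
Here $\Gamma_j(S)$ is the set of last vertices of the paths of $\mcl P_j$ that start in $S\subseteq T_j$.
\begin{enumerate}[label=(\roman*)]
\item The interiors of all the paths are disjoint from each other and from $W$, and their union with $W$ is $9\ell^4\alpha$-sparse.
\item If $|S|\leq2s$, then $|\Gamma_j(S)|\geq30|S|$.
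\item If $|S|\geq s$, then $|R_j\setminus\Gamma_j(S)|<s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $D=\ell^3$ and $\eta=10^{-8}$.
For each $j$ and each $u\in T_j$, start $D$ independent random walks of length $\ell$ from $u$.
Each step goes to a uniformly random out-neighbor or in-neighbor, as prescribed by $\omega_j$, except that the last step chooses only among such neighbors in $R_j$.
Order the walks starting at each vertex.
Discard a walk if it repeats a vertex or its interior meets $W$.
Also discard it if its interior meets the interior of a walk from another vertex, or of an earlier walk from the same vertex.
Let $\mcl P_j$ consist of the remaining walks for $j$.

For $S\subseteq T_j$ and $S'\subseteq R_j$, let $e_j(S,S')$ be the number of walks for $j$ from $S$ to $S'$, including discarded ones.
Write its expectation as $Dq_j(S,S')$.
Let $P_j$ be the product of the $\ell$ normalized adjacency matrices of $G$ or its reverse prescribed by $\omega_j$.
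The uniformity of $R_j$ and the spectral hypothesis give
\begin{equation}\label{eq:walkmix}
 \frac{\mathbf 1_S^{\mathsf T}P_j\mathbf 1_{S'}}{3\theta}\leq q_j(S,S')\leq\frac{3\,\mathbf 1_S^{\mathsf T}P_j\mathbf 1_{S'}}{\theta},
 \qquad
 \left|\mathbf 1_S^{\mathsf T}P_j\mathbf 1_{S'}-\frac{|S||S'|}n\right|\leq\frac{\sqrt{|S||S'|}}{d}.
\end{equation}

Measure distances in the underlying undirected graph of $G$.
A ball of radius $4\ell$ has at most $\Delta=(2d)^{5\ell}$ vertices, and $\log\Delta=o(D)$.
Call a set \emph{connected} if it is connected in the graph that joins vertices at distance at most $\ell$.
We define three kinds of bad event, each with a \emph{support}.

For a vertex $v$, let $E_v$ be the event that the interior steps of the walks visit in- or out-neighbors of $v$ more than $8\ell D\alpha d$ times.
Its support is $\{v\}$.
Since $T_j$ is $\alpha$-sparse, the expected number of walks for $j$ at any given vertex after one step is at most $D\alpha$.
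This bound persists at every interior step, because the transition matrices are doubly stochastic.
So the expected number of visits is at most $4\ell D\alpha d$.
Each walk contributes at most $\ell$ visits, and hence $\Pr(E_v)\leq e^{-D\alpha d}\leq e^{-D}$.

For a vertex $u$, let $E'_u$ be the event that more than $\eta D$ walks from $u$ are discarded.
Its support is $\{u\}$.
Expose the walks from all other vertices first.
With probability at least $1-\Delta e^{-D}$, they do not cause $E_v$ for any $v$ within distance $\ell$ of $u$.
In that case, each of the at most $2D$ walks from $u$ is discarded with probability at most
\[
 \ell\left(9\ell^4\alpha+\frac{2D\ell}{d}\right)+\frac3{\theta d}\leq\frac{10}\ell,
\]
conditionally on the earlier ones.
Thus $\Pr(E'_u)\leq\Delta e^{-D}+2^{2D}(10/\ell)^{\eta D}\leq(\Delta+1)e^{-D}$.

Finally, for each $j$ and all $S\subseteq T_j$ and $S'\subseteq R_j$ with $S\cup S'$ nonempty and connected, consider the event that
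\begin{equation}\label{eq:discrepancy}
 e_j(S,S')\leq Dq_j(S,S')+\eta D(|S|+|S'|)
\end{equation}
fails.
Its support is $S\cup S'$.
By Hoeffding's inequality, its probability is at most $e^{-2\eta^2D|S\cup S'|}$.

Every bad event whose support has size $z$ therefore has probability at most $\Delta^{-10z}$.
A given vertex lies in at most $(e\Delta)^z$ connected sets of size $z$, and so in the supports of at most $\Delta^{2z}$ such events.
Each event is determined by the walks starting within distance $2\ell$ of its support.
Hence it is mutually independent of the events whose supports are at distance more than $4\ell$ from its own.
Give weight $\Delta^{-4z}$ to an event with support of size $z$.
The events on which it depends have total weight at most $z\Delta\sum_{z'\geq1}\Delta^{-2z'}\leq2z/\Delta$.
Since $\Delta^{-10z}\leq\Delta^{-4z}e^{-4z/\Delta}$, the local lemma gives an outcome in which no bad event occurs.

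In this outcome (i) holds.
Moreover, \eqref{eq:discrepancy} holds for all pairs $S,S'$, because both sides are additive over the connected components of $S\cup S'$.
Whenever $S'\supseteq\Gamma_j(S)$, we have $e_j(S,S')\geq(1-\eta)D|S|$, and so
\begin{equation}\label{eq:final}
 (1-\eta)|S|\leq q_j(S,S')+\eta(|S|+|S'|).
\end{equation}

If (ii) fails for $S$, take $S'=\Gamma_j(S)$.
Then $|S'|<30|S|\leq0.03\,\theta n$, and \eqref{eq:walkmix} gives $q_j(S,S')\leq|S|/10$.
This contradicts \eqref{eq:final}.
If (iii) fails, there are sets $S\subseteq T_j$ and $S''\subseteq R_j\setminus\Gamma_j(S)$, both of size $s$.
Take $S'=R_j\setminus S''$.
By \eqref{eq:walkmix}, $q_j(S,S')=s-q_j(S,S'')\leq(1-10^{-4})s$.
Since $|S'|\leq3\theta n\leq6003s$, this again contradicts \eqref{eq:final}.
\end{proof}

Next, we cover the complement of a sparse set by paths whose endpoints form a much sparser set.
We first restore regularity, and then split the vertices into layers, as in Alon's work on linear arboricity \cite{Alon}.

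\begin{lemma}\label{lem:cover}
If $W$ is $\ell^{-10}$-sparse, then $G-W$ can be partitioned into directed paths whose set of endpoints is $\ell^{-31}$-sparse.
\end{lemma}

\begin{proof}
Put $\delta=\ell^{-10}\leq\varepsilon/6$, $V'=V(G)\setminus W$ and $r=\lfloor d/2\rfloor$.
We claim that $G[V']$ has an $r$-regular spanning subdigraph $G'$.
By the max-flow min-cut theorem, it suffices to show that $e(S,T)\geq dj/2$ for all $S,T\subseteq V'$ with $j=|S|+|T|-|V'|>0$.
By symmetry, assume that $|S|\leq|T|$.
The set $T'=V'\setminus T$ has size $|S|-j$, and
\[
 e(S,T)\geq(1-\delta)d|S|-e(S,T').
\]
If $j\geq2\delta|S|$, then the bound $e(S,T')\leq d|T'|$ gives $e(S,T)\geq dj-\delta d|S|\geq dj/2$.
Otherwise $|S|\leq2n/3$.
The expander mixing lemma, applied to $S$ and a superset of $T'$ of size $|S|$, gives
\[
 e(S,T')\leq d|S|\cdot\frac{|S|}n+\lambda|S|\left(1-\frac{|S|}n\right)\leq\left(1-\frac\varepsilon3\right)d|S|.
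\]
Hence $e(S,T)\geq\delta d|S|\geq dj/2$, which proves the claim.

Let $L=\ell^{32}$ and $\rho=(1-\frac1{2L})r/L$.
Place each vertex of $V'$ in one of $L$ layers uniformly at random, and independently mark it with probability $1/L$.
Let $Z$ be the set of vertices that are marked or lie in the first or last layer.
We ask that $Z$ be $(6/L)$-sparse in $G$.
We also ask that, in $G'$, every vertex have at least $\rho$ out-neighbors and at most $\rho$ unmarked out-neighbors in each layer, and likewise for in-neighbors.
The conditions at a given vertex fail with probability at most $O(L)e^{-\Omega(d/L^3)}$, where $d/L^3\geq d^{0.04}$.
They are independent of those at all but $O(d^2)$ other vertices.
By the local lemma, all the conditions can be met.

By Hall's theorem, the arcs from layer $i$ to layer $i+1$ contain a matching covering the unmarked vertices of layer $i$.
They also contain one covering the unmarked vertices of layer $i+1$.
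By the Mendelsohn--Dulmage theorem, a single matching covers both sets.
These matchings, over all $i<L$, partition $V'$ into directed paths with endpoints in $Z$.
\end{proof}

It remains to put the pieces together.

\begin{proof}[Proof of Theorem \ref{thm:gap}]
For an orientation $\omega$ of a path, let $\bar\omega$ be the orientation with every arc reversed.
Let $\zeta$ be the zigzag orientation of a path of length $\ell$.

We first build the structure that will absorb the leftover paths.
Put $\theta_0=\ell^{-30}$ and $s_0=\lfloor\theta_0n/2000\rfloor$.
Take three disjoint sets from Lemma \ref{lem:uniform} with parameter $\theta_0$, and use vertices of the third to make the first two equal in size.
This gives disjoint $\theta_0$-uniform sets $A,B$ with $|A|=|B|$.
Apply Lemma \ref{lem:walks} with $W=A\cup B$, $\alpha=6\theta_0$ and
\[
 (T_1,R_1,\omega_1)=(A,B,\zeta),\qquad(T_2,R_2,\omega_2)=(B,A,\bar\zeta).
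\]
Every path obtained is a zigzag from $A$ to $B$, when read in the appropriate direction.
Let $H$ be the union of these zigzags.
Let $Y\supseteq A$ and $X\supseteq B$ be the sets of tails and heads of its arcs.
The set $V(H)=X\cup Y$ is $\ell^{-25}$-sparse, and $k=|X|=|Y|$ satisfies $\ell^{-30}n/3\leq k\leq\ell^{-25}n$.

Next, we build the routers.
Put $\theta=\ell^{-20}$ and $s=\lfloor\theta n/2000\rfloor$.
Choose disjoint $\theta$-uniform sets $T,R$ outside $H$.
Apply Lemma \ref{lem:walks} with $W=V(H)\cup T\cup R$, $\alpha=7\theta$, $T_1=T_2=T\cup R$, $R_1=R_2=R$ and $(\omega_1,\omega_2)=(\zeta,\bar\zeta)$.
Let $J_1$ be the digraph on $T\cup R$ with an arc $uv$ whenever $\mcl P_1$ has a path from $u$ to $v$ or $\mcl P_2$ has a path from $v$ to $u$.
By (ii) and (iii), $J_1$ is an $s$-router with reservoir $R$ and $|T|\geq s$ terminals.
Keeping one path for each arc gives an $\ell$-zigzag subdivision $\widehat J_1$ of $J_1$ in $G$.

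The set $T'=V(H)\cup V(\widehat J_1)$ is $63\ell^{-16}$-sparse.
Choose a $\theta$-uniform set $R'$ disjoint from it.
Apply Lemma \ref{lem:walks} in the same way to $T'$ and $R'$, with $W=T'\cup R'$ and $\alpha=\ell^{-15}$, and with the directed orientation in place of $\zeta$.
This gives a directed subdivision $\widehat J_2$ of an $s$-router with terminals $T'$, and $V(\widehat J_2)$ is $\ell^{-10}$-sparse.
Since
\[
 k\ell\log^2(2\ell s/k)=O(\ell^{-24}n\log^2\ell)\leq c_0s,
\]
Theorem \ref{thm:merger} gives a merger $U\subseteq G$ with entries $X$ and exits $Y$.
Its vertex set is $\ell^{-10}$-sparse.

By Lemma \ref{lem:cover}, we can partition $G-V(U)$ into directed paths whose endpoints form an $\ell^{-31}$-sparse set.
Let $A^*$ and $B^*$ be disjoint copies of the sets of their last and first vertices.
Then $|A^*|=|B^*|\leq\ell^{-31}n\leq s_0$.
Form a bipartite graph with parts $A\cup A^*$ and $B\cup B^*$.
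Its edges are the zigzags from $A$ to $B$ that make up $H$, the arcs of $G$ from $A^*$ to $B$, and the arcs of $G$ from $A$ to $B^*$.

Each vertex of $A^*$ has at least $\theta_0d/3$ neighbors in $B$, while each vertex of $B$ has at most $\ell^{-31}d$ neighbors in $A^*$.
So every $S\subseteq A^*$ has at least $\ell|S|/3\geq3|S|$ neighbors in $B$, and similarly for subsets of $B^*$.
The other hypotheses of Lemma \ref{lem:closing}, with parameter $s_0$, follow from parts (ii) and (iii) of Lemma \ref{lem:walks}.
Let $M$ be the resulting perfect matching.

Take the odd-numbered arcs of the zigzags in $M$, the even-numbered arcs of the other zigzags, the arcs of $M$ incident to $A^*\cup B^*$, and the paths partitioning $G-V(U)$.
Together they form a directed $Y$--$X$ linkage whose interiors partition $V(G)\setminus V(U)$.
By $(*)$, $G$ has a directed Hamilton cycle.
\end{proof}

\end{document}
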